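\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title{Approximating Maximum Independent Set\\ without the Lasserre Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of Song's theorem~\cite{s26}, which sharpens a result of Lovett~\cite{l26}. The theorem says that, for integers $1\le t\le\sqrt{\log N}/12$, deterministic time $N^{O(t)}$ suffices to find $2^t$ independent vertices in an $N$-vertex graph with independence number at least $2^{-t}N$. Our proof uses no Lasserre hierarchy, no conditioning, and no dyadic decomposition. Given weights on the vertices, we maximize one concave function of an $N\times N$ matrix. If the maximizer has large norm, it rounds to an independent set. Otherwise its rows supply new weights that favor the hidden independent set more strongly.

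Following random branches of the same algorithm gives the approximation ratio $N/2^{\Omega(\sqrt{\log N})}$ in randomized polynomial time.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Let $G=(V,E)$ be a simple graph with $N$ vertices. A set of pairwise nonadjacent vertices is called independent, and $\alpha(G)$ is the largest size of such a set. Computing $\alpha(G)$ is NP-hard~\cite{k72}, so one looks for an independent set of size at least $\alpha(G)/R$ with the ratio $R$ as small as possible. A single vertex achieves $R=N$.

For a long time, efficient algorithms saved only powers of $\log N$. In polynomial time, Boppana and Halld\'orsson~\cite{bh92} reached $R=O(N/(\log N)^2)$, and Feige~\cite{f04} reached $R=O(N(\log\log N)^2/(\log N)^3)$. By work of H{\aa}stad~\cite{h99} and Zuckerman~\cite{z07}, saving a factor $N^\epsilon$ is NP-hard for each fixed $\epsilon>0$. Khot and Ponnuswami~\cite{kp06} excluded even a saving of $2^{(\log N)^{3/4+\epsilon}}$, unless NP has randomized quasi-polynomial-time algorithms.

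Lovett~\cite{l26} recently saved a factor $2^{\Omega((\log N)^{1/3})}$ in quasi-polynomial time, using ideas from the work of Kelley and Meka~\cite{km23} in additive combinatorics. Song~\cite{s26} refined the analysis and raised the exponent from $1/3$ to $1/2$. Both algorithms solve a high level of the Lasserre hierarchy~\cite{l01} and condition its solution repeatedly. Song's is the only earlier proof of the exponent $1/2$ that we know.

\subsection{Our result}
\label{sec:our_result}

Our main contribution is a simpler proof of Song's theorem, with the same range of $t$ and the same time bound.

\begin{theorem}[Song~\cite{s26}; informal version of Theorem~\ref{thm:main_formal}]
\label{thm:main_informal}
For integers $1\le t\le\sqrt{\log N}/12$, an independent set with at least $2^t$ vertices can be found in deterministic time $N^{O(t)}$ whenever $\alpha(G)\ge2^{-t}N$. Hence deterministic time $N^{O(\sqrt{\log N})}$ suffices for the ratio $N/2^{\Omega(\sqrt{\log N})}$.
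\end{theorem}

Beyond H\"older's inequality, the proof relies on two classical tools, the Schur product theorem and the ellipsoid method. Both are also used in~\cite{s26}.

Every convex program that we solve has polynomial size, and the time $N^{O(t)}$ comes only from branching. Choosing the branches at random gives the same ratio in polynomial time (Theorem~\ref{thm:randomized}). To our knowledge, this consequence is new. It is not needed for Theorem~\ref{thm:main_informal}.

\begin{table}[!ht]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Reference & Approximation ratio & Size of each convex program & Time \\
\hline
Lovett~\cite{l26} & $N/2^{\Omega((\log N)^{1/3})}$ & $N^{O((\log N)^{1/3})}$ & $N^{O((\log N)^{1/3})}$ \\
Song~\cite{s26} & $N/2^{\Omega(\sqrt{\log N})}$ & $N^{O(\sqrt{\log N})}$ & $N^{O(\sqrt{\log N})}$ \\
Theorem~\ref{thm:main_formal} & $N/2^{\Omega(\sqrt{\log N})}$ & one $N\times N$ matrix & $N^{O(\sqrt{\log N})}$ \\
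Theorem~\ref{thm:randomized} & $N/2^{\Omega(\sqrt{\log N})}$ & one $N\times N$ matrix & $N^{O(1)}$, randomized \\
\hline
\end{tabular}
\caption{Algorithms that save more than a power of $\log N$.}
\end{table}

\section{Technique Overview}
\label{sec:overview}

\subsection{The Method of Lovett and Song}

\paragraph{Step 1: Solve the hierarchy.}
Compute a pseudo-distribution on independent sets with $O(t)$ levels. Keep the set $U$ of vertices whose marginals exceed a threshold.

\paragraph{Step 2: Condition.}
Entrywise powers of the normalized covariance matrix are positive semidefinite. If $U$ spans many edges, this forces many positive correlations, so conditioning on a vertex raises the marginals on part of $U$. Song sorts the correlations into dyadic classes and picks one class by a weighted pigeonhole argument.

\paragraph{Step 3: Account for the lost vertices.}
An induction tracks the conditioning set, the threshold, and $|U|$. Song compares the loss in $|U|$ with the gain in the threshold at each scale. The result is a set of size $2^{-O(t^2)}N$ and edge density at most $2^{-t-1}$.

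\paragraph{Step 4: Search and round.}
This set is located by trying all conditioning sets and thresholds, and the greedy algorithm is run on it.

\subsection{Our Techniques}

Fix an unknown independent set $I$ with $|I|\ge2^{-t}N$. Let $p:=16t$, and let $q$ be the conjugate exponent.

\paragraph{Step 1: Track one number.}
We keep a vector $y\ge0$ with $\|y\|_q\le1$ and follow its total weight $y(I)$ on $I$. The uniform vector has $y(I)\ge2^{-t}N^{1/p}$, and every such vector has $y(I)\le N^{1/p}$. So $y(I)$ can grow by a constant factor only $O(t)$ times.

\paragraph{Step 2: Solve one small program.}
We maximize $\frac32y^\top Xy-\frac1p\|X\|_p^p$, where the norm is entrywise, over positive semidefinite matrices $X$ that vanish on the edges and have diagonal at most $1/2$. The analysis compares the maximizer with just two other matrices.

\paragraph{Step 3: Round or branch.}
If $\|X\|_p>1$, comparison with the zero matrix shows that $X$ has a large rank-one part. That part gives a distribution on $V$ under which edges are rare, and hence a large independent set. If $\|X\|_p\le1$, comparison with $\frac12\one_I\one_I^\top$ shows that one of $N+1$ vectors read off from $X$ has more weight on $I$ than $y$ does. We try them all.

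\paragraph{Origins of the ideas.}
The plan of making $O(t)$ increments and then applying a Tur\'an-type bound is Lovett's~\cite{l26}. So is the use of the Schur product theorem for this problem; he builds on the spectral positivity of~\cite{km23,klm24} and points to a related use in~\cite{jmtz25}. Our Lemma~\ref{lem:edges} is a norm version of his odd-moment argument, analogous to the majorant inequality of Hardy and Littlewood~\cite{hl35}. The idea of trading lost vertices against gains at a fixed rate is Song's~\cite{s26}. Here the normalization makes that trade automatically: for $y=|U|^{-1/q}\one_U$, the weight $y(I)$ is $|U|^{1/p}$ times the density of $I$ in $U$. Our program is a variant of Lov\'asz's theta function~\cite{l79}. Rounding from a dominant rank-one part appears, for the Frobenius norm, in the work of Barak, Kothari, and Steurer~\cite{bks17}.

\section{Preliminaries}
\label{sec:preliminaries}

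We write $\log$ for $\log_2$. For $S\subseteq V$ and $y\in\R^V$, let $\one_S$ be the indicator vector of $S$, and let $y(S):=\sum_{u\in S}y_u$. Norms and inner products of matrices are entrywise: $\|X\|_p^p=\sum_{u,v}|X_{uv}|^p$ and $\langle X,Z\rangle=\sum_{u,v}X_{uv}Z_{uv}$. The notation $X\succeq Z$ means that $X-Z$ is symmetric and positive semidefinite. A sum over $u\sim v$ runs over ordered pairs of adjacent vertices.

The Schur product theorem~\cite{s11} states that an entrywise product of positive semidefinite matrices is positive semidefinite. It limits how much a rank-one part of $X$ can place on the zero entries of $X$.

\begin{lemma}[Weight on the edges]
\label{lem:edges}
Let $p\ge2$ be an even integer. If $X\succeq xx^\top$ and $X_{uv}=0$ for all $uv\in E$, then
\[
\sum_{u\sim v}(x_ux_v)^p\le(\|X\|_p/2)^p.
\]
\end{lemma}

\begin{proof}
Put $P:=xx^\top$ and $M:=X-P$. For $0\le j\le p$, the number $c_j:=\sum_{u,v}P_{uv}^{p-j}M_{uv}^j$ is nonnegative, since by Schur's theorem it is the sum of the entries of a positive semidefinite matrix. Hence
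\[
\sum_{u\sim v}(2x_ux_v)^p\le\|P-M\|_p^p=\sum_{j=0}^p(-1)^j\binom pjc_j\le\sum_{j=0}^p\binom pjc_j=\|X\|_p^p.
\]
The first step holds because $P-M=2P$ on the edges. The two equalities are binomial expansions.
\end{proof}

Independent sets will come from the weighted Tur\'an theorem of Motzkin and Straus. We include its standard proof, which is an algorithm.

\begin{lemma}[Motzkin and Straus~\cite{ms65}]
\label{lem:motzkin_straus}
Given a rational probability vector $\pi\in\R^V$, one can find in deterministic polynomial time an independent set of size at least $1/Q(\pi)$, where $Q(\pi):=\sum_u\pi_u^2+\sum_{u\sim v}\pi_u\pi_v$.
\end{lemma}

\begin{proof}
Suppose that the support of $\pi$ contains an edge $uv$. The terms of $Q$ involving only $u$ and $v$ add up to $(\pi_u+\pi_v)^2$, so $Q$ changes linearly as mass moves between $u$ and $v$. We can thus move all the mass of one of them to the other without increasing $Q$. After fewer than $N$ moves the support $J$ is independent, and then $Q=\sum_{u\in J}\pi_u^2\ge1/|J|$.
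\end{proof}

We use the ellipsoid method in its textbook form.

\begin{fact}[{\cite[Theorem~4.3.13]{gls88}}]
\label{fact:ellipsoid}
Let $K\subseteq\R^d$ be a closed convex set lying between two given concentric Euclidean balls of positive radius. Let $f:\R^d\to\R$ be concave, and let $\epsilon>0$. With oracles for membership in $K$ and for $f$, one can deterministically find a rational point $x$ within distance $\epsilon$ of $K$ such that $f(x)\ge f(z)-\epsilon$ whenever the $\epsilon$-ball around $z$ lies in $K$. The time is polynomial in $d$ and in the bit lengths of the center, the radii, and $\epsilon$, which are rational.
\end{fact}

\section{Proof of the main theorem}
\label{sec:proof}

Section~\ref{sec:program} attaches a matrix $X$ to each weighting of the vertices. Section~\ref{sec:rounding} treats the case $\|X\|_p>1$, and Section~\ref{sec:increment} treats the case $\|X\|_p\le1$. Section~\ref{sec:complete} deduces the main theorem. Section~\ref{sec:randomized} adds the randomized algorithm.

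Fix an integer $1\le t\le\sqrt{\log N}/12$, so that $N\ge2^{144t^2}$, and set
\[
p:=16t,\qquad q:=\frac p{p-1},\qquad L:=N^{1/p}\ge2^{9t}.
\]
By H\"older's inequality, $w(S)\le L$ for every $S\subseteq V$ whenever $\|w\|_q\le1$.

\begin{definition}[Weighting]
A weighting is a nonnegative vector $y\in\R^V$ with $\|y\|_q\le1$ whose entries are integer multiples of $1/N$. For a nonnegative $w$ with $\|w\|_q\le1$, rounding each entry down to such a multiple gives a weighting $\widehat w$. It satisfies $\widehat w(S)\ge w(S)-1$ for every $S\subseteq V$.
\end{definition}

\subsection{Solving the convex program}
\label{sec:program}

For a weighting $y$, we maximize the concave function $f$ over the convex set $\K$, where
\[
f(X):=\tfrac32y^\top Xy-\tfrac1p\|X\|_p^p,\qquad
\K:=\{X\succeq0:X_{uv}=0\text{ for }uv\in E,\ X_{uu}\le\tfrac12\text{ for }u\in V\}.
\]
The gradient of $f$ at $X$ is $\frac32yy^\top-B$, where $B_{uv}:=X_{uv}^{p-1}$. Note that $\langle B,X\rangle=\|X\|_p^p$. An exact maximizer satisfies Eq.~\eqref{eq:stationary} below with $0$ on the right, so the next lemma only deals with numerical precision.

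\begin{lemma}[First-order condition]
\label{lem:stationary}
Given a weighting $y$, one can compute in deterministic time $N^{O(1)}$ a rational $X\in\K$ such that
\begin{equation}
\label{eq:stationary}
\bigl\langle\tfrac32yy^\top-B,\ Z-X\bigr\rangle\le\tfrac1{10}\qquad\text{for every }Z\in\K.
\end{equation}
\end{lemma}

\begin{proof}
Matrices in $\K$ have entries in $[-\frac12,\frac12]$. Take as coordinates the entries on or above the diagonal that are not indexed by edges. Then $\K$ lies between the balls of radii $1/8$ and $N$ around $\Id/4$, and Gaussian elimination tests membership. Let $X'$ be the output of Fact~\ref{fact:ellipsoid} for $\epsilon:=N^{-7}$.

Put $\sigma(Z):=(1-8\epsilon)Z+8\epsilon\,\Id/4$. By convexity, $\K$ contains the $\epsilon$-ball around $\sigma(Z)$ for every $Z\in\K$. It follows that $X:=\sigma(X')$ lies in $\K$, and that $f(X')\ge f(\sigma(Z))-\epsilon$ for every $Z\in\K$. Applying $\sigma$ to $X'$ or to $Z$ moves each entry by at most $8\epsilon$, while the entries of the gradient stay within $[-\frac52,\frac52]$. So $f$ changes by at most $20N^2\epsilon$, and $f(X)\ge\max_\K f-41N^2\epsilon\ge\max_\K f-N^{-4}$.

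For $Z\in\K$, let $g(s):=f(X+s(Z-X))$. On $[0,1]$ we have $g''\ge-(p-1)2^{2-p}N^2\ge-N^2$, so
\[
N^{-4}\ge g(s)-g(0)\ge sg'(0)-N^2s^2/2.
\]
Taking $s=N^{-3}$ gives $g'(0)\le2/N\le1/10$, which is Eq.~\eqref{eq:stationary}.
\end{proof}

\subsection{Rounding a matrix of large norm}
\label{sec:rounding}

Testing Eq.~\eqref{eq:stationary} at $Z=0$ shows that a matrix of large norm has a large rank-one part.

\begin{lemma}[Rounding]
\label{lem:rounding}
Let $y$ and $X$ be as in Lemma~\ref{lem:stationary}. If $\|X\|_p>1$, then an independent set of size at least $2^t$ can be found in deterministic time $N^{O(1)}$.
\end{lemma}

\begin{proof}
With $Z=0$, Eq.~\eqref{eq:stationary} gives $\frac32y^\top Xy\ge\|X\|_p^p-\frac1{10}\ge\frac9{10}\|X\|_p$. Put $x:=Xy/\sqrt{y^\top Xy}$. The Cauchy--Schwarz inequality $(a^\top Xy)^2\le(a^\top Xa)(y^\top Xy)$, valid for all $a\in\R^V$, says that $X\succeq xx^\top$. Moreover,
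\begin{equation}
\label{eq:rank_one}
\tfrac12\|X\|_p\le\tfrac56y^\top Xy=\tfrac56\langle x,y\rangle^2\le\tfrac56\|x\|_p^2,
\end{equation}
where the last step is H\"older's inequality.

Let $\pi_u:=x_u^p/\|x\|_p^p=(Xy)_u^p/\|Xy\|_p^p$, which defines a rational probability vector. Lemma~\ref{lem:edges} and Eq.~\eqref{eq:rank_one} give $\sum_{u\sim v}\pi_u\pi_v\le(5/6)^p$. Since $x_u^2\le X_{uu}\le\frac12<\frac12\|X\|_p$, Eq.~\eqref{eq:rank_one} also gives $\sum_u\pi_u^2\le\max_u\pi_u\le(5/6)^{p/2}$. Using $(5/6)^4<1/2$, we obtain
\[
Q(\pi)\le2(5/6)^{8t}\le2^{1-2t}\le2^{-t}.
\]
Now apply Lemma~\ref{lem:motzkin_straus}.
\end{proof}

\subsection{Weight increment}
\label{sec:increment}

Suppose instead that $\|X\|_p\le1$. We split each row $B_v$ of $B$ into its length and its direction:
\[
z_v:=\|B_v\|_q,\qquad b^v_u:=|B_{vu}|/z_v,
\]
with $b^v:=0$ if $z_v=0$. Then $\|b^v\|_q\le1$, and $\|z\|_q^q=\|X\|_p^p\le1$ because $(p-1)q=p$. The \emph{children} of $y$ are the $N+1$ weightings $\widehat z$ and $\widehat{b^v}$, $v\in V$. The entries of $z$ and $b^v$ have rational $p$-th powers, so the children can be computed exactly in time $N^{O(1)}$.

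\begin{lemma}[Weight increment]
\label{lem:increment}
Let $y$ and $X$ be as in Lemma~\ref{lem:stationary}, with $\|X\|_p\le1$. For every independent set $I$ with $y(I)\ge10$, some child $y'$ of $y$ has $y'(I)\ge1.1\,y(I)$.
\end{lemma}

\begin{proof}
Since $I$ is independent, $Z:=\frac12\one_I\one_I^\top$ belongs to $\K$. Therefore
\[
\tfrac34y(I)^2-\tfrac12\sum_{u,v\in I}B_{vu}\le\tfrac1{10}+\tfrac32y^\top Xy-\|X\|_p^p\le2.
\]
The first step is Eq.~\eqref{eq:stationary}, and the second uses H\"older's inequality $y^\top Xy\le\|y\|_q^2\|X\|_p\le1$. As $y(I)\ge10$, we conclude that
\begin{equation}
\label{eq:increment}
1.46\,y(I)^2\le\tfrac32y(I)^2-4\le\sum_{u,v\in I}|B_{vu}|=\sum_{v\in I}z_v\,b^v(I).
\end{equation}
The last sum is at most $z(I)\cdot\max_vb^v(I)$, and $1.46>1.2^2$. So one of the vectors $z,b^v$ has weight at least $1.2\,y(I)$ on $I$. Rounding it down costs at most $1\le0.1\,y(I)$.
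\end{proof}

\subsection{Completing the proof of the main theorem}
\label{sec:complete}

The weight of an independent set cannot grow past $L$, so the rounding case must occur within $p$ generations.

\begin{theorem}[Formal version of Theorem~\ref{thm:main_informal}]
\label{thm:main_formal}
There is a deterministic algorithm that, given an $N$-vertex graph $G$ and an integer $1\le t\le\sqrt{\log N}/12$, runs in time $N^{O(t)}$ and returns an independent set of size at least $2^t$ whenever $\alpha(G)\ge2^{-t}N$. Hence, with $T:=\lfloor\sqrt{\log N}/12\rfloor$, an independent set of size at least $\alpha(G)2^T/N$ can be found in every graph in deterministic time $N^{O(\sqrt{\log N})}$.
\end{theorem}

\begin{proof}
We grow a tree of weightings. Its root $y^0$ is the uniform vector $N^{-1/q}\one_V$, rounded down. At each node $y$ of depth less than $p$, compute $X$ by Lemma~\ref{lem:stationary}. If $\|X\|_p>1$, return the set from Lemma~\ref{lem:rounding} and halt. Otherwise attach the children of $y$. At most $(N+1)^p$ nodes are processed, so the time is $N^{O(t)}$ on every graph.

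Let $I$ be independent with $|I|\ge2^{-t}N$. Since $L\ge2^{9t}$,
\[
y^0(I)\ge2^{-t}L-1\ge2^{-t-1}L\ge10.
\]
If no set is returned, then $p$ applications of Lemma~\ref{lem:increment} lead to a weighting $y$ with
\begin{equation}
\label{eq:too_large}
y(I)\ge1.1^{16t}\,2^{-t-1}L>2^{2t}\,2^{-t-1}L\ge L,
\end{equation}
where the second step uses $1.1^8>2$. This contradicts $y(I)\le L$.

For the last assertion, run the algorithm with $t=T$ if $T\ge1$. A returned set has size at least $2^T\ge\alpha(G)2^T/N$. If $T=0$ or no set is returned, then $\alpha(G)2^T/N\le1$, and any one vertex will do.
\end{proof}

\subsection{A consequence in polynomial time}
\label{sec:randomized}

Eq.~\eqref{eq:increment} also shows that a random child makes progress with probability $2^{-O(t)}$. Polynomially many random branches can therefore replace the whole tree.

\begin{theorem}[Randomized polynomial time]
\label{thm:randomized}
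Both outputs in Theorem~\ref{thm:main_formal} can be obtained by a randomized algorithm in time $N^{O(1)}$, with failure probability at most $e^{-\sqrt N}$.
\end{theorem}

\begin{proof}
Walk down from the root for at most $p$ steps, applying Lemma~\ref{lem:rounding} as soon as $\|X\|_p>1$. At any other node, toss a fair coin. On heads, move to $\widehat z$. On tails, move to $\widehat{b^v}$, where $v$ is drawn with probability proportional to the integer $N\widehat z_v+1\ge Nz_v$. These integers sum to at most $2NL$. To draw $v$ with fair coins, pad their sum to the next power of two and abandon the walk if the padding is drawn. Each $v$ is then drawn with probability at least $z_v/(4L)$.

Let $I$ be independent with $|I|\ge2^{-t}N$. Consider a node with $\|X\|_p\le1$ and $s:=y(I)\ge2^{-t-1}L$. Call a move good if it reaches a child with weight at least $1.1s$ on $I$. If $z(I)\ge1.2s$, then heads gives a good move. Otherwise, let $D:=\{v:b^v(I)\ge1.2s\}$. Since $b^v(I)\le L$, Eq.~\eqref{eq:increment} gives
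\[
1.46s^2\le1.44s^2+L\,z(D),\qquad\text{so}\qquad z(D)\ge\frac{s^2}{50L}\ge\frac{4^{-t}L}{200}.
\]
Every $v\in D$ gives a good move. In both cases the move is good with probability at least $4^{-t}/1600\ge2^{-13t}$.

By Eq.~\eqref{eq:too_large}, a walk cannot make $p$ good moves. It therefore returns an independent set of size at least $2^t$ with probability at least $2^{-13tp}=2^{-208t^2}\ge N^{-3/2}$. The probability that $N^2$ independent walks all fail is at most $e^{-\sqrt N}$. The approximation guarantee follows as in Theorem~\ref{thm:main_formal}.
\end{proof}

\begin{thebibliography}{JMTZ25}

\bibitem[BH92]{bh92}
Ravi Boppana and Magn\'us M. Halld\'orsson.
Approximating maximum independent sets by excluding subgraphs.
\emph{BIT}, 32:180--196, 1992.

\bibitem[BKS17]{bks17}
Boaz Barak, Pravesh K. Kothari, and David Steurer.
Quantum entanglement, sum of squares, and the log rank conjecture.
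In \emph{STOC}, 2017.

\bibitem[Fei04]{f04}
Uriel Feige.
Approximating maximum clique by removing subgraphs.
\emph{SIAM Journal on Discrete Mathematics}, 18:219--225, 2004.

\bibitem[GLS88]{gls88}
Martin Gr\"otschel, L\'aszl\'o Lov\'asz, and Alexander Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}.
Springer, 1988.

\bibitem[H{\aa}s99]{h99}
Johan H{\aa}stad.
Clique is hard to approximate within $n^{1-\epsilon}$.
\emph{Acta Mathematica}, 182:105--142, 1999.

\bibitem[HL35]{hl35}
G. H. Hardy and J. E. Littlewood.
Notes on the theory of series (XIX): A problem concerning majorants of Fourier series.
\emph{Quarterly Journal of Mathematics}, 6:304--315, 1935.

\bibitem[JMTZ25]{jmtz25}
Zhihan Jin, Aleksa Milojevi\'c, Istv\'an Tomon, and Shengtong Zhang.
From small eigenvalues to large cuts, and Chowla's cosine problem.
arXiv preprint, 2025.

\bibitem[Kar72]{k72}
Richard M. Karp.
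Reducibility among combinatorial problems.
In \emph{Complexity of Computer Computations}, pages 85--103. Plenum, 1972.

\bibitem[KLM24]{klm24}
Zander Kelley, Shachar Lovett, and Raghu Meka.
Explicit separations between randomized and deterministic for number-on-forehead communication.
In \emph{STOC}, 2024.

\bibitem[KM23]{km23}
Zander Kelley and Raghu Meka.
Strong bounds for 3-progressions.
In \emph{FOCS}, 2023.

\bibitem[KP06]{kp06}
Subhash Khot and Ashok Kumar Ponnuswami.
Better inapproximability results for MaxClique, chromatic number and Min-3Lin-Deletion.
In \emph{ICALP}, 2006.

\bibitem[Las01]{l01}
Jean B. Lasserre.
Global optimization with polynomials and the problem of moments.
\emph{SIAM Journal on Optimization}, 11:796--817, 2001.

\bibitem[Lov79]{l79}
L\'aszl\'o Lov\'asz.
On the Shannon capacity of a graph.
\emph{IEEE Transactions on Information Theory}, 25:1--7, 1979.

\bibitem[Lov26]{l26}
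Shachar Lovett.
Approximating independent sets using additive combinatorics.
arXiv:2610.25047, 2026.

\bibitem[MS65]{ms65}
T. S. Motzkin and E. G. Straus.
Maxima for graphs and a new proof of a theorem of Tur\'an.
\emph{Canadian Journal of Mathematics}, 17:533--540, 1965.

\bibitem[Sch11]{s11}
Issai Schur.
Bemerkungen zur Theorie der beschr\"ankten Bilinearformen mit unendlich vielen Ver\"anderlichen.
\emph{Journal f\"ur die reine und angewandte Mathematik}, 140:1--28, 1911.

\bibitem[Son26]{s26}
Zhao Song.
Improved quasi-polynomial-time approximation for maximum independent set.
arXiv preprint, October 2026.

\bibitem[Zuc07]{z07}
David Zuckerman.
Linear degree extractors and the inapproximability of max clique and chromatic number.
\emph{Theory of Computing}, 3:103--128, 2007.

\end{thebibliography}

\section*{Acknowledgments and AI Disclosure}
The statement of Theorem~\ref{thm:main_formal} is due to Song, and the sources of the ideas we reuse are listed in Section~\ref{sec:overview}. This paper, including its proofs, was written by an AI system.

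\end{document}
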